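\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\jr}{\langle r\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Self-similar blow-up for Hartree equations]{Stable self-similar blow-up for slightly supercritical Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing generalized Hartree equation in 4d when it is slightly $L^2$-supercritical. We construct an exact self-similar blow-up solution whose profile bifurcates from the $L^2$-critical ground state. We then prove that it is asymptotically stable, with no symmetry assumption: an open set of $H^1$ data blows up at the self-similar rate and converges to this profile. This establishes, in 4d and near the critical power, the blow-up scenario conjectured by Yang, Roudenko and Zhao. The spectral property used for the corresponding NLS result fails for the Hartree equation. We replace it by an exact dissipation identity around the profile and a Liouville theorem for the linearized operator, which we derive from Newton's theorem and the multipole expansion. No numerical input is used.
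\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing generalized Hartree equation in 4d,
\begin{equation}\label{gH}
\begin{cases}
iu_t+\Delta u+\mathbf V[u]\,u=0,\quad \mathbf V[u]=\big(|x|^{-\gamma}*|u|^p\big)|u|^{p-2},\quad x\in\R^4,\\
u(x,0)=u_0(x)\in H^1(\R^4),
\end{cases}
\end{equation}
with $2\le\gamma<4$ and $p\ge2$. For $p=2$ it is the mean-field equation of a Bose gas with a long-range attraction. For $\gamma=2$ the interaction is Newtonian. The scaling $u\mapsto\lambda^\alpha u(\lambda x,\lambda^2t)$ preserves the equation and the $\dot H^\sigma$ norm, where
\[
\alpha=\frac{6-\gamma}{2(p-1)},\qquad \sigma=2-\alpha .
\]
If $\sigma<1$, then \eqref{gH} is locally well-posed in $H^1$, mass and energy are conserved, and a solution continues as long as its $H^1$ norm is bounded \cite{AR1}.

The $L^2$-critical case $\sigma=0$ is $\gamma=p=2$. Its ground state $Q$ is the unique positive radial $H^1$ solution of
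\begin{equation}\label{Qeq}
\Delta Q-Q+V_0Q=0,\qquad V_0=|x|^{-2}*Q^2,
\end{equation}
see \cite{KLR}. In that case, solutions with the pseudo-conformal blow-up rate were built by Krieger, Lenzmann \& Rapha\"el \cite{KLR}, and minimal mass blow-up is classified in \cite{MXZ,MMZ}. For collision blow-up, see \cite{SW}.

For $\sigma>0$, virial arguments show that blow-up occurs \cite{AR1,AR2}, but they do not describe it. The natural candidates are the self-similar solutions
\begin{equation}\label{ss}
u(x,t)=\lambda(t)^{-\alpha-i/b}\,Q_\sigma\big(x/\lambda(t)\big),\qquad \lambda(t)=\sqrt{2b(T-t)},
\end{equation}
where $b>0$ and $Q_\sigma\in\dot H^1$ solve
\begin{equation}\label{prof}
\Delta Q_\sigma-Q_\sigma+ib(\alpha+y\cdot\nabla)Q_\sigma+\mathbf V[Q_\sigma]Q_\sigma=0 .
\end{equation}
Yang, Roudenko \& Zhao \cite[Conjecture 2]{YRZ} conjectured, for the Newtonian kernel, that stable supercritical blow-up has the form \eqref{ss} with a single-bump profile. They studied the initial value problem for the radial profile equation. The parameters for which its solution has no fast oscillation at infinity were located numerically, and stability was observed in radial simulations.

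More is known for the nonlinear Schr\"odinger equation (NLS) with a slightly supercritical power. Merle, Rapha\"el \& Szeftel \cite{MRS} found an open set of data with the self-similar rate. Bahri, Martel \& Rapha\"el \cite{BMR} constructed exact profiles, and Li \cite{Li1,Li2} proved their asymptotic stability in dimensions up to ten. For computer-assisted constructions away from the critical power, see \cite{DS,DF}.

The proofs in \cite{MRS,Li2} use the spectral property of Merle \& Rapha\"el \cite{MR}, which asserts that two virial operators are positive up to finitely many directions. This fails for the Hartree equation. One of the two operators is $-\Delta+\frac12x\cdot\nabla V_0$, whose potential behaves like $-\|Q\|_{2}^2|x|^{-2}$ at infinity. Since $\|Q\|_{2}^2\ge2$ exceeds the Hardy constant (Lemma \ref{L:Q}), there are infinitely many negative directions. Accordingly, the linearization around $Q$ is expected to have infinitely many internal modes \cite{KLR}.

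Our goal is to construct the profile and to prove its stability in spite of this. To our knowledge, neither has been done for an $L^2$-supercritical focusing Hartree equation. The first result gives the profile.

\begin{theorem}\label{T1}
There is $\sigma_0>0$ such that, whenever $\gamma\ge2$, $p\ge2$ and $0<\sigma<\sigma_0$, equation \eqref{prof} has a smooth radial solution $Q_\sigma$ for some $b>0$, with the following properties.
\begin{enumerate}
\item[a.] $|Q_\sigma|$ is positive and strictly decreasing, $r^{\alpha+i/b}Q_\sigma(r)$ has a nonzero limit as $r\to\infty$, and $|\nabla^jQ_\sigma|\le C_\sigma\jr^{-\alpha-j}$ for $j\le2$.
\item[b.] As $\sigma\to0$, we have $Q_\sigma\to Q$ in $\dot H^1(\R^4)$ and $b\,|\log\sigma|\to\pi$.
\end{enumerate}
\end{theorem}

The second result shows that this profile attracts all nearby solutions, radial or not.

\begin{theorem}\label{T2}
If $\sigma_0$ is small enough, then for each such pair $(\gamma,p)$ there are $\delta,\nu,C>0$ with the following property. Let $u_0\in H^1(\R^4)$ satisfy $\delta_0:=\|u_0-Q_\sigma\|_{\dot H^1}<\delta$. Then the solution of \eqref{gH} blows up at a finite time $T$, and there are $x_*\in\R^4$ and $\theta_*\in\R$ such that, with $\lambda(t)=\sqrt{2b(T-t)}$,
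\[
u(x,t)=\frac{e^{i\theta_*}}{\lambda(t)^{\alpha+i/b}}\big(Q_\sigma+\varepsilon(t)\big)\Big(\frac{x-x_*}{\lambda(t)}\Big),\qquad
\|\varepsilon(t)\|_{\dot H^1}\le C\delta_0\,\lambda(t)^\nu .
\]
Moreover, $|T-\frac1{2b}|+|x_*|+|\theta_*|\le C\delta_0$. In particular,
\[
\big(2b(T-t)\big)^{\frac{1-\sigma}2}\|\nabla u(t)\|_{2}\to\|\nabla Q_\sigma\|_{2}\quad\text{as }t\to T .
\]
\end{theorem}

These data form an open subset of $H^1$ that contains functions in $C_c^\infty$. The choice $\gamma=2$, $p>2$ gives the scenario of \cite{YRZ} in 4d for $p$ near $2$. The choice $p=2$, $\gamma>2$ gives it for the cubic Hartree equation. We do not treat other dimensions or larger values of $\sigma$.

Our starting point is the method by which Arora \& Roudenko \cite{AR2}, following Lenzmann \cite{L}, found the kernel of the linearized Hartree operator. Newton's theorem and spherical harmonics turn the nonlocal problem into ODEs to which sign arguments apply. We carry this method from the kernel to all nonzero frequencies, and show that no eigenfunction there decays as fast as $Q$. We combine this with an exact identity for the linearized energy around $Q_\sigma$. It shows that a mode of the profile which is not damped must, in the limit $\sigma\to0$, decay as fast as $Q$. In this way the internal modes never have to be counted or located.

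Section \ref{S:Q} contains the Liouville theorem. We construct the profile in Section \ref{S:prof}, prove its linear stability in Section \ref{S:lin}, and finish the proof of Theorem \ref{T2} in Section \ref{S:mod}.

\smallskip
\textbf{Notation.} We write $r=|y|$, $\jr=(1+r^2)^{1/2}$, $\Lambda=2+y\cdot\nabla$, $K=|y|^{-\gamma}$, and $\|\cdot\|_q$ for the $L^q(\R^4)$ norm. The angular part of the gradient is $\nabla_\omega$, and $\dot H^1=\{f\in L^4:\nabla f\in L^2\}$. Note that
\[
0\le p-2,\ \gamma-2\lesssim\sigma,\qquad \alpha p\le4-\sigma .
\]
The subscript $\sigma$ stands for the pair $(\gamma,p)$. In Sections \ref{S:prof} and \ref{S:lin}, $\sigma$ is small, $o(1)$ refers to $\sigma\to0$, and constants are independent of $\sigma$ unless we say that $\sigma$ is fixed.

\section{Linearized equation around $Q$}\label{S:Q}

The linearization of the critical equation around $e^{it}Q$ is $f_t=\mathcal Lf$, where $\mathcal L(f_1,f_2)=(L_-f_2,-L_+f_1)$ and
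\[
L_-=-\Delta+1-V_0,\qquad L_+f=L_-f-2Q\big(|y|^{-2}*(Qf)\big).
\]

\subsection{Properties of $Q$, $L_+$ and $L_-$}
We recall from \cite{KLR,MXZ,Chen} the following facts. The function $Q$ is smooth, decreasing and exponentially decaying. With $M=\|Q\|_2^2$, it gives equality in
\begin{equation}\label{GN}
\int\big(|y|^{-2}*|f|^2\big)|f|^2\le\frac2M\,\|f\|_2^2\,\|\nabla f\|_2^2 .
\end{equation}
Furthermore,
\begin{equation}\label{ker}
L_-\ge0,\quad\ker L_-=\Span\{Q\},\quad L_+\ge0\text{ on }Q^\perp,\quad\ker L_+=\Span\{\partial_jQ\}.
\end{equation}
Direct computation gives
\begin{equation}\label{alg}
L_+Q=-2V_0Q,\quad L_+\Lambda Q=-2Q,\quad L_-(y_jQ)=-2\partial_jQ,\quad L_-(r^2Q)=-4\Lambda Q .
\end{equation}
Thus $L_+\ge0$ on spherical harmonics of degree $\ell\ge1$, and its quadratic form vanishes there only on $\Span\{\partial_jQ\}$. On radial functions $L_+$ is invertible with exactly one negative eigenvalue, so its form cannot be nonpositive on a plane. Since $(L_+Q,Q)<0$, it follows that
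\begin{equation}\label{radpos}
(L_+f,f)>0\quad\text{for all radial }f\ne0\text{ with }f\perp V_0Q .
\end{equation}

We will use Perron's theorem \cite[Chapter X, Theorem 11.2]{Ha}. It states that if $x\not\equiv0$ solves a linear system $x'=(\mathbf A+o(1))x$ as $r\to\infty$, then $r^{-1}\log|x|$ tends to the real part of an eigenvalue of $\mathbf A$. Moreover, the components of $x$ in the generalized eigenspaces with a different real part are $o(|x|)$. For instance, it gives $Q'/Q\to-1$.

Put $A=V_0-1$, $B=2\pi Q$ and $M(r)=\int_{|y|<r}Q^2$. By \eqref{Qeq} and Newton's theorem,
\begin{equation}\label{AB}
-\Delta A=B^2,\qquad-\Delta B=AB,\qquad A'=-2M(r)/r^3 .
\end{equation}

\begin{lemma}\label{L:Q}
We have $2\le M\le8$, $A\le B$ and $2r^2B<35/4$.
\end{lemma}

\begin{proof}
Hardy's inequality gives $V_0\le\|\nabla Q\|_2^2$, so equality in \eqref{GN} forces $M\ge2$. For $f=e^{-r^2/2}$ the left side of \eqref{GN} equals $\frac12\|f\|_2^4$, and $\|\nabla f\|_2^2=2\|f\|_2^2$. Hence $M\le8$.

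By \eqref{AB}, $(-\Delta+B)(A-B)=0$, and $A-B\to-1$ at infinity. The maximum principle gives $A\le B$.

Let $\kappa=-Q'/(rQ)\ge0$. Then $r\kappa'=r^2\kappa^2-4\kappa+A$. Differentiating, we find
\[
(r^5Q^2\kappa')'=2r^5Q^2\big(\kappa^2-M(r)/r^4\big).
\]
Suppose that $\kappa'>0$ on some maximal interval. The function $r^5Q^2\kappa'$ is positive inside and tends to $0$ at both ends, which may be $0$ or $\infty$. So its derivative is positive at one point and negative at a later one. But $\kappa^2-M(r)/r^4$ increases on the interval, because $Q$ is decreasing. This contradiction shows that $\kappa'\le0$. In particular, $\kappa>0$ on $[0,\infty)$.

Hence $\log Q^2$ is a convex function of $x=r^2$. Let $x^2Q^2$ be maximal at $x_0$, where $Q=Q_0$. The slope of $\log Q^2$ there is $-2/x_0$, so
\[
M=\pi^2\int_0^\infty xQ^2\,dx\ge\pi^2Q_0^2\int_0^\infty xe^{2-2x/x_0}\,dx=\frac{e^2}{16}\max(r^2B)^2 .
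\]
Therefore $(2r^2B)^2\le512/e^2<70<(35/4)^2$.
\end{proof}

\subsection{A Liouville theorem}
The first step below is a sign argument from infinity, of the kind used to exclude embedded eigenvalues for NLS \cite{Pe,CGP}; see also \cite{Kim}. The other steps deal with the multipole tail of the potential, which has no counterpart for NLS.

\begin{proposition}\label{P:Liou}
Let $\mu\in\C\setminus\{0\}$ and $\mathcal L(f_1,f_2)=\mu(f_1,f_2)$. If $e^{cr}f_j\in H^1(\R^4)$ for $j=1,2$ and all $c<1$, then $f_1=f_2=0$.
\end{proposition}

\begin{proof}
Suppose not. We have $f_1\perp Q$, and so by \eqref{ker}
\[
0\le(L_-f_2,f_2)(L_+f_1,f_1)=-\mu^2|(f_1,f_2)|^2 .
\]
If $(f_1,f_2)=0$, then $L_-f_2=0$, whence $f_1=f_2=0$. Thus $\mu=\pm i\omega$ with $\omega>0$. Taking the real or imaginary part of $(f_1,\mp if_2)$ and projecting on a spherical harmonic $Y$ of degree $\ell$, we obtain a nonzero real solution of
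\[
L_+F=\omega G,\qquad L_-G=\omega F,\qquad (F,G)=r^{-3/2}\big(f(r),g(r)\big)Y .
\]
Write $|y|^{-2}*(QF)=2\pi r^{-3/2}\phi(r)Y$. Put $\nu_\ell=(\ell+1)^2-\frac14$ and $U=\nu_\ell r^{-2}-A$. Then $f,g,\phi$ vanish at $0$, and
\begin{equation}\label{sys}
f''=Uf-\omega g-2B\phi,\qquad g''=Ug-\omega f,\qquad\phi''=\nu_\ell r^{-2}\phi-Bf .
\end{equation}
The functions $f,g,f',g'$ are $O(e^{-cr})$ for all $c<1$. The multipole expansion reads
\begin{equation}\label{multi}
\phi(r)=\frac{\phi_\infty}{r^{\ell+1/2}}-\frac1{2\ell+2}\int_r^\infty\Big(\frac{s^{\ell+3/2}}{r^{\ell+1/2}}-\frac{r^{\ell+3/2}}{s^{\ell+1/2}}\Big)Bf\,ds,
\end{equation}
where $(2\ell+2)\phi_\infty=\int_0^\infty s^{\ell+3/2}Bf\,ds$. By \eqref{ker} and \eqref{alg} we have $F\perp Q$ and $G\perp\partial_jQ$, and then $F\perp y_jQ$. So $\phi_\infty=0$ if $\ell\le1$. Finally, $u_\pm=(f\pm g)/2$ and $S=B\phi$ satisfy
\begin{equation}\label{upm}
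u_\pm''=(U\mp\omega)u_\pm-S .
\end{equation}

\textbf{Step 1:} \emph{The case $\phi_\infty=0$.} The vector $(u_\pm,u_\pm',\phi,\phi')$ is $O(e^{-cr})$ for all $c<1$. It solves a system whose limit matrix has the eigenvalues $0$, $\pm\sqrt{1-\omega}$ and $\pm\sqrt{1+\omega}$. By Perron's theorem it is asymptotic to the eigendirection of $-\sqrt{1+\omega}$. Thus, after a change of sign, $f>0>g$ for large $r$.

Let $(r_1,\infty)$ be the maximal interval where $f>0>g$. On it $\phi<0$ by \eqref{multi}. Hence $f(-f''+Uf)<0$ and $g(-g''+Ug)<0$ there. One of $f,g$ vanishes at $r_1$. Extending it by zero to $(0,r_1)$, we contradict $L_-\ge0$.

\textbf{Step 2:} \emph{The case $\phi_\infty\ne0$, outer region.} Now $\ell\ge2$, so $\nu_\ell\ge35/4$. Lemma \ref{L:Q} and \eqref{AB} give
\begin{equation}\label{Uprop}
\nu_\ell r^{-2}>2B,\qquad U>B,\qquad U'=-2\big(\nu_\ell-M(r)\big)r^{-3}<0 .
\end{equation}
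We may assume $\phi_\infty>0$. Since $\phi(0)=0$, the derivative $\phi'$ has a largest zero $r_*>0$. On $(r_*,\infty)$ both $\phi$ and $S$ are positive and decreasing. Since $\phi''(r_*)\le0$, \eqref{sys} and \eqref{Uprop} yield
\begin{equation}\label{f2phi}
f(r_*)>2\phi(r_*)>0 .
\end{equation}

We have $S'/S\to-1$. Perron's theorem for $(u_+,u_+',S)$ then shows that $u_+/S\to-1/\omega$, so $u_+<0$ for large $r$. Consider the Sonine-type function
\[
H=(u_+')^2-(U-\omega)u_+^2+2Su_+,\qquad H'=-U'u_+^2+2S'u_+ .
\]
It vanishes at infinity, and it increases wherever $r\ge r_*$ and $u_+<0$. At a largest zero of $u_+$ in $[r_*,\infty)$ we would have both $H<0$ and $H\ge0$. Therefore $u_+<0$ and $H<0$ on $[r_*,\infty)$. The latter gives $|u_+'|<\sqrt U|u_+|+S/\sqrt U$. Since $S<U\phi$,
\begin{equation}\label{uplus}
u_+'-\sqrt U\,u_+>-\sqrt U\,\phi\quad\text{at }r_* .
\end{equation}

Next, $u_-(r_*)=f(r_*)-u_+(r_*)>0$. The maximum principle in \eqref{upm} gives $u_->0$ on $[r_*,\infty)$, so $g<0$ there. If $f'(r_*)>0$, then $f$ has a maximum at some $r>r_*$ with $f(r)>f(r_*)$. At that point $Uf\le\omega g+2B\phi<2U\phi$, so $f(r)<2\phi(r_*)$, against \eqref{f2phi}. Hence $f'(r_*)\le0$. Writing $g=2u_+-f$ and using \eqref{f2phi} and \eqref{uplus}, we see that $z=g'-\sqrt Ug$ is positive at $r_*$.

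\textbf{Step 3:} \emph{Inner region.} With $d=f-2\phi$, the system \eqref{sys} gives
\begin{gather*}
f''=(U-B)f+Bd-\omega g,\qquad d''=(\nu_\ell r^{-2}+B)d+(B-A)f-\omega g,\\
z'+\sqrt U\,z=-\omega f-(\sqrt U)'g .
\end{gather*}
Let $(r_1,r_*]$ be the maximal interval on which $f$, $d$ and $-g$ are positive. There $f$ and $d$ are convex, with nonpositive slope at $r_*$. So they stay above their values at $r_*$. Also $z'+\sqrt Uz<0$, so $z>0$ on the interval. Thus $g\exp(-\int_{r_*}^r\sqrt U)$ is increasing and stays below $g(r_*)$. None of the three functions can therefore vanish at a point $r_1>0$. Hence $r_1=0$, and $f\ge f(r_*)$ contradicts $f(0)=0$.
\end{proof}

\section{Self-similar profiles}\label{S:prof}

Put $\eta=\sigma b$ and $Q_\sigma=e^{-ibr^2/4}P$. Then \eqref{prof} becomes
\begin{equation}\label{Peq}
\Delta P+(U_0+V)P=0,\qquad U_0=\tfrac14b^2r^2-1-i\eta,
\end{equation}
with $V=\mathbf V[P]$. We look for $b$ in $I_\sigma=\big[3/|\log\sigma|,\,4/|\log\sigma|\big]$, so that $\eta\le e^{-3/b}$. As in \cite{BMR}, we match a regular solution to one that is outgoing beyond the turning point $r=2/b$.

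\subsection{Outgoing solutions}

\begin{lemma}\label{L:free}
For $b\in I_\sigma$, the equation $\zeta''+U_0\zeta=0$ has a solution without zeros on $[0,\infty)$ such that $n=\zeta'/\zeta$ is continuous in $(r,b)$ and satisfies the following.
\begin{enumerate}
\item[a.] $n=i\sqrt{b^2r^2/4-1}+O(b^{1/3})$, where $i\sqrt{-x}=-\sqrt x$ for $x>0$.
\item[b.] $\Re n\le-4/5$ for $r\le1/b$, and $\Re n\le-1/(3r)$ for $r\ge1/b$.
\item[c.] $\sup|1/n|+\int|(1/n)'|$ is $O(1)$ on $[0,1/b]$ and $O(b^{-1/3})$ on $[0,\infty)$.
\item[d.] For $r\ge3/b$ we have $n'=O(b)$ and
\[
n=\frac{ibr}2-\frac{\frac12-\sigma+\frac ib}r+e,\qquad|e|+b^{-1}|\Re e|\lesssim(br)^{-3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=r-2/b$ and $t=b^{1/3}x$, so that $U_0=bx(1+bx/4)-i\eta$. For $|t|\ge1$ let $k=\sqrt{U_0}$, with $\arg k=o(1)$ if $x>0$ and $\arg k=\pi/2+o(1)$ if $x<0$. Then $|k^{(j)}|\lesssim|k||x|^{-j}$ and $|kx|\gtrsim|t|^{3/2}$. We solve $n'+n^2+U_0=0$ in three regions, with $T$ a large constant.

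\emph{The region $t\ge T$.} Let $a=k'/(2k)$ and $n_1=ik-a+(a'-a^2)/(2ik)$. Then $\varrho=n_1'+n_1^2+k^2=O(|k|^{-1}x^{-3})$. We have
\[
\Re a=(1+o(1))\frac r{2x(r+2/b)},\qquad\frac r{2x(r+2/b)}\ge\max\Big\{\frac1{2r},\frac1{4x}\Big\},\qquad|\Im k|\lesssim\frac\sigma x .
\]
In particular, $\Re n_1\le0$. So the equation
\[
v(r)=\int_r^\infty e^{2\int_r^sn_1}\,(v^2+\varrho)(s)\,ds
\]
is solved by contraction in the class $|v|\le C|k|^{-1}x^{-2}$. The function $n=n_1+v$ solves the Riccati equation, depends continuously on $b$, and satisfies
\begin{equation}\label{LG}
n=ik-a+O(|k|^{-1}x^{-2}).
\end{equation}
This gives b.\ in this region, and the expansion in d.

\emph{The region $|t|\le T$.} As a function of $t$, $N=b^{-1/3}n$ solves $N'+N^2+t=o(1)$ locally uniformly. By \eqref{LG}, every limit of $N$ is $i\sqrt t+O(1/t)$ at $+\infty$. So the limit is $\mathsf a'/\mathsf a$, where $\mathsf a(t)=\mathrm{Bi}(-t)+i\,\mathrm{Ai}(-t)$. By \cite[\S9.7 and (9.11.4)]{DLMF},
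\[
|\mathsf a(t)|^2=\pi^{-3/2}\int_0^\infty\tau^{-1/2}e^{-t\tau-\tau^3/12}\,d\tau ,
\]
and $\mathsf a'/\mathsf a=-|t|^{1/2}(1+O(|t|^{-3/2}))$ at $-\infty$. Thus $\mathsf a\neq0$ and $\Re(\mathsf a'/\mathsf a)<0$ on $\R$. By continuous dependence, $n$ extends to $|t|\le T$. There $-\Re n\sim|n|\sim b^{1/3}$ and $|n'|\lesssim b^{2/3}$.

\emph{The region $t\le-T$.} Write $n=ik(1+v)$, so that
\[
v'=-ik(2+v)v-(k'/k)(1+v).
\]
Hence $|v|'\ge|k||v|-C/|x|$ while $0<|v|\le1/2$. Choose $C_1$ large and then $T$ large. The bound $|v|<C_1|t|^{-3/2}$ holds at $t=-T$, and the differential inequality preserves it as $r$ decreases. Therefore $n=ik+O(1/|x|)$.

In both outer regions $n'=-(n-ik)(n+ik)=O(|k/x|)$, so $|(1/n)'|\lesssim|kx|^{-1}$. The remaining assertions follow.
\end{proof}

Let $X$ be the space of continuous real radial functions with finite norm $\sup\jr^{3/2}|V|$. Let $V$ lie in a bounded subset of $X$, and put $V_1=V-3/(4r^2)$. The function $P_+=r^{-3/2}\zeta h$ solves \eqref{Peq} on $[1,\infty)$ if
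\begin{equation}\label{Volt}
h(r)=1-\int_r^\infty\Big(\zeta(s)^2\int_r^s\zeta^{-2}\Big)V_1h\,ds,\quad\text{and then}\quad h'=\zeta^{-2}\int_r^\infty\zeta^2V_1h\,ds .
\end{equation}
By Lemma \ref{L:free}b, $|\zeta|$ is decreasing. Write $\zeta^{-2}=-(\zeta^{-2})'/(2n)$ and integrate by parts. By Lemma \ref{L:free}c, the kernel in parentheses is $O(s^{1/3})$. So the Volterra equation has a unique bounded solution, and
\begin{equation}\label{hb}
h=1+O(r^{-1/6}),\qquad h'=O(r^{-1/2}).
\end{equation}
Let $P_-$ be the regular radial solution of \eqref{Peq} with $P_-(0)=1$.

The same definitions make sense for $\sigma=b=0$, with $\zeta=e^{-r}$. We normalize $\zeta(0)=1$ in all cases. By dominated convergence and Gronwall's inequality, $P_\pm$ are continuous in $(V,b)$ with values in $C^1_{\rm loc}$. For the same reason they converge as $\sigma\to0$ to their counterparts for $\sigma=b=0$, uniformly in $V$ and $b\in I_\sigma$.

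\subsection{Matching}

\begin{proposition}\label{P:prof}
For small $\sigma$ there are $b\in I_\sigma$ and a smooth radial solution $P=We^{i\theta}$, $W>0$, of \eqref{Peq} with $V=\mathbf V[P]$. As $\sigma\to0$, $P\to Q$ in $C^2_{\rm loc}$ and $b|\log\sigma|\to\pi$. For $r\ge1$, $P$ is a multiple of $P_+$ and $|h|\sim1$. Finally,
\begin{equation}\label{Wb}
W\lesssim\epsilon(r)\jr^{-\alpha},\qquad V\lesssim\jr^{-7/4},\qquad\text{where }\ \epsilon(r)=e^{-\frac12\min\{r,1/b\}} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathbf w=(V,a)$ range over a small closed ball $\mathbf B\subset X\times\R$ with center $\mathbf w_0=(V_0,Q(1))$. Define
\[
P=\frac{aP_-}{P_-(1)}\ \text{ on }[0,1],\qquad P=\frac{aP_+}{P_+(1)}\ \text{ on }[1,\infty),\qquad J=\frac{P_+'(1)}{P_+(1)}-\frac{P_-'(1)}{P_-(1)} .
\]
For $\sigma=b=0$ and $\mathbf w=\mathbf w_0$ we get $P=Q>0$. By continuity and \eqref{hb}, we have $|P|\sim1$ on $[0,1]$ and $|h|\sim1$ on $[1,\infty)$, provided $\mathbf B$ and $\sigma$ are small. Parts b.\ and d.\ of Lemma \ref{L:free} give $|P|\lesssim\epsilon\jr^{-\alpha}$. We will use the elementary bound
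\begin{equation}\label{conv}
|y|^{-\gamma-j}*\jr^{-c}\lesssim(4-c)^{-1}\jr^{4-\gamma-j-c},\qquad3\le c<4,\quad j=0,1 .
\end{equation}
With $c=15/4$ it shows that $\mathbf V[P]\lesssim\jr^{-7/4}$, and that the functions $\mathbf V[P]$ are locally equicontinuous. Hence
\[
\mathcal T_{\sigma,b}(\mathbf w)=\big(V-\mathbf V[P],\ \Re J\big)\in X\times\R
\]
is continuous in $(\mathbf w,b)$ and differs from $\mathbf w$ by a compact map. As $\sigma\to0$ it converges to $\mathcal T_{0,0}$, uniformly on $\mathbf B\times I_\sigma$.

The map $\mathcal T_{0,0}$ is smooth, because the Volterra series are analytic in $V$. It vanishes at $\mathbf w_0$, and its derivative $\mathbf D$ there is the identity plus a compact operator. Let $(\dot V,\dot a)\in\ker\mathbf D$. The corresponding variation $\dot P$ is radial, decays exponentially and is $C^1$ across $r=1$. It solves $L_-\dot P=\dot VQ$ with $\dot V=2|y|^{-2}*(Q\dot P)$. So $L_+\dot P=0$, and \eqref{ker} gives $\dot P=0$, hence $(\dot V,\dot a)=0$. Thus $\mathbf D$ is invertible.

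Next, the flux $j=r^3\Im(\bar PP')$ satisfies $j'=\eta r^3|P|^2$ for $r\ne1$, and it jumps by $a^2\Im J$ at $r=1$. Hence
\begin{equation}\label{flux}
a^2\Im J=j(3/b)-\sigma b\int_0^{3/b}|P|^2r^3\,dr .
\end{equation}
The integral is comparable to $1$. By Lemma \ref{L:free}a and \eqref{hb},
\[
j(3/b)\sim|\zeta(3/b)|^2=\exp\Big(-\frac2b\int_0^2\sqrt{1-z^2/4}\,dz+O(b^{-2/3})\Big)=e^{-(\pi+o(1))/b}.
\]
Since $3<\pi<4$, $\Im J$ is negative at the left endpoint of $I_\sigma$ and positive at the right one.

Let $\mathrm{pr}$ be the nearest-point projection of $\R$ onto $I_\sigma$. If first $\mathbf B$ and then $\sigma$ are small, the compact map
\[
(\mathbf w,b)\mapsto\big(\mathbf w-\mathbf D^{-1}\mathcal T_{\sigma,b}(\mathbf w),\ \mathrm{pr}(b-\Im J)\big)
\]
sends $\mathbf B\times I_\sigma$ into itself. By Schauder's theorem it has a fixed point. The signs just found show that $b$ is not an endpoint. So $J=0$ and $V=\mathbf V[P]$.

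Since $P$ has no zeros, it is smooth by elliptic regularity. Identity \eqref{flux} gives $b|\log\sigma|\to\pi$. Lastly, $\mathcal T_{0,0}(\mathbf w)=o(1)$ forces $\mathbf w\to\mathbf w_0$. Then $P\to Q$ in $C^2_{\rm loc}$ by the radial ODE.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We first record the properties of $P$ that drive the stability argument. Define
\[
\rho=r^{-4}\int_0^rW^2s^3\,ds,\qquad q=-\big(\log(r^{3/2}W)\big)' .
\]
The flux identity and its derivative read
\begin{equation}\label{theta}
W^2\theta'=\eta\,r\rho,\qquad W^2\theta''=\eta\,(W^2+2rq\rho),\qquad\Div(W^2\nabla\theta)=\eta W^2 .
\end{equation}

\begin{lemma}\label{L:shape}
We have $\rho\sim\jr^{-2\alpha}$ and $(p-2)\jr^2V=o(1)$, uniformly in $r$. There is a constant $R_0$ such that $q\ge1/2$ on $[R_0,1/b]$ and $q\ge1/(4r)$ on $[R_0,\infty)$.
\end{lemma}

\begin{proof}
For $r\le3/b$, the bound on $\rho$ follows from \eqref{Wb} and $b^\sigma\to1$. For $r\ge3/b$, Lemma \ref{L:free} gives
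\[
\eta r^4\rho=j(r)\sim br\,|\zeta(r)|^2\sim j(3/b)\,(br)^{2\sigma}\sim\eta\,r^{2\sigma}.
\]
Next, $W^p\lesssim e^{-r}+e^{-1/b}\jr^{-\alpha p}$. Use \eqref{conv} with $c=\alpha p$, and note that $4-\gamma-2\alpha(p-1)=-2$. This gives $\jr^2V\lesssim1+\sigma^{-1}e^{-1/b}$, which proves the second claim.

We have $q=-\Re(n+h'/h)$, so $q\ge1/2$ on $[R_0,1/b]$ by \eqref{hb}. Let $r\ge1/b$. From \eqref{Volt} and \eqref{Wb} we get $h'=O(r^{-3/4})$. Also $(p-2)|\Re n|\lesssim1/r$. With \eqref{conv}, this yields $(V_1h)'=O(r^{-5/2})$. Writing $\zeta^2=(\zeta^2)'/(2n)$ in \eqref{Volt}, we obtain
\begin{equation}\label{hprime}
|h'(r)|\le\Big|\frac{V_1h}n\Big|(r)+\int_r^\infty\Big|\Big(\frac{V_1h}n\Big)'\Big|\,ds\lesssim b^{-1/3}r^{-3/2}\le b^{1/6}r^{-1}.
\end{equation}
Lemma \ref{L:free}b now gives $q\ge1/(4r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\sigma$. By \eqref{conv} and \eqref{hprime}, $V=O(r^{-2})$ and $V'=O(r^{-3})$. The first inequality in \eqref{hprime} and Lemma \ref{L:free}d then give $h'=O(r^{-3})$. Therefore
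\begin{equation}\label{logder}
\frac{Q_\sigma'}{Q_\sigma}=n+\frac{h'}h-\frac3{2r}-\frac{ibr}2=-\frac{\alpha+i/b}r+O(r^{-3}).
\end{equation}
Inserting this in \eqref{prof} gives $Q_\sigma''=O(r^{-2})Q_\sigma$. This proves the asymptotics and the bounds in a.

We have $W'<0$ on $[R_0,\infty)$ by Lemma \ref{L:shape}. The same holds on $(0,R_0]$, because $W\to Q$ in $C^2_{\rm loc}$ and $\kappa>0$ in the proof of Lemma \ref{L:Q}. Finally, the first equality in \eqref{logder} gives $|Q_\sigma'|\lesssim W/(1+br)$ uniformly in $\sigma$. With \eqref{Wb} and the local convergence, this shows that $Q_\sigma\to Q$ in $\dot H^1$.
\end{proof}

\section{Linearized equation around $Q_\sigma$}\label{S:lin}

Write $u=\lambda^{-\alpha-i/b}w(x/\lambda,s)$, where $\lambda=\sqrt{2b(T-t)}$ and $ds=\lambda^{-2}dt$. Then \eqref{gH} becomes
\begin{equation}\label{weq}
w_s=\cA_0w+i\mathbf V[w]w,\qquad\cA_0=i(\Delta-1)-b(\alpha+y\cdot\nabla).
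\end{equation}
The linearization at $Q_\sigma$ is the $\R$-linear operator $\cA=\cA_0+\mathcal B$, where
\[
\mathcal B\xi=iV\xi+iQ_\sigma\cK\big(\Re(\xi/Q_\sigma)\big),\qquad\cK f=pW^{p-2}K*(W^pf)+(p-2)Vf .
\]
The symmetries of \eqref{gH} give
\[
\cA(iQ_\sigma)=0,\qquad\cA\,\partial_jQ_\sigma=b\,\partial_jQ_\sigma,\qquad\cA Z=2bZ,\quad Z=(\alpha+i/b+y\cdot\nabla)Q_\sigma .
\]
These six functions span a space $\cS\subset\dot H^1$. The aim of this section is the following result.

\begin{proposition}\label{P:lin}
Fix a small $\sigma$. There is a bounded projection $\Pi$ of $\dot H^1$ onto $\cS$, commuting with $e^{s\cA}$, such that $\|e^{s\cA}(1-\Pi)\|\to0$ as $s\to+\infty$.
\end{proposition}

\subsection{Reduction to eigenvalues}
We use the Stein--Weiss inequality \cite{StW}: if $a_1,a_2<2$ and $a_1+a_2=4-\gamma$, then $f\mapsto r^{-a_1}K*(r^{-a_2}f)$ is bounded on $L^2(\R^4)$. The bound is locally uniform in the exponents. Put $\beta=(4-\gamma)/2$, so that $\alpha(p-1)=\beta+1$.

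Fix $\sigma$. The free group is
\begin{equation}\label{free}
e^{s\cA_0}\xi(y)=e^{-is}\lambda^\alpha\big(e^{it\Delta}\xi\big)(\lambda y),\qquad\lambda=e^{-bs},\quad t=\frac{1-\lambda^2}{2b}.
\end{equation}
It multiplies the $\dot H^1$ norm by $e^{-b(1-\sigma)s}$. This decay above the critical regularity also underlies \cite{Li1}. The group preserves the Schwartz class. Hence $C_c^\infty$ is a core for $\cA_0$, and its domain is $\{\xi\in\dot H^1:\cA_0\xi\in\dot H^1\}$. Theorem \ref{T1}a and the Stein--Weiss inequality, with $(a_1,a_2)=(\beta,\beta)$ and $(\beta+\frac12,\beta-\frac12)$, give
\[
\|\mathcal B\xi\|_{\dot H^1}\lesssim\|\jr^{-1}\nabla\xi\|_2+\|\jr^{-3/2}\xi\|_2 .
\]
So $\mathcal B$ is bounded, and $\cA$ generates a group and has the same core and domain.

By local smoothing \cite{CS}, $f\mapsto e^{it\Delta}f$ is compact from $L^2$ to $L^2_{\rm loc}(\R^{4+1})$. Therefore $\int_0^1\|\mathcal Be^{s\cA_0}\xi_n\|_{\dot H^1}\,ds\to0$ whenever $\xi_n\rightharpoonup0$. By Duhamel's formula, $e^{\cA}-e^{\cA_0}$ is compact. Thus the semigroup is quasi-compact. By \cite[Theorem V.3.7]{EN}, the generalized eigenvectors of the complexification of $\cA$ with $\Re\mu\ge0$ span a finite-dimensional space, and $e^{s\cA}$ decays exponentially on its spectral complement. Proposition \ref{P:lin} will follow once we show that
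\begin{equation}\label{goal}
\Re\mu\ge0\ \text{ and }\ (\cA-\mu)\xi\in\cS\quad\Longrightarrow\quad\xi\in\cS ,
\end{equation}
where $\xi$ and $\cS$ are complexified.

\subsection{A Lyapunov functional}
We make the ground state substitution $\xi=Q_\sigma\chi$, $\chi=\chi_1+i\chi_2$, and keep the symbols $\cA$ and $\cS$ in the new variable. Then
\begin{equation}\label{Achi}
\cA\chi=i\Delta_W\chi+i\cK\chi_1-2\nabla\theta\cdot\nabla\chi,\qquad\Delta_W=W^{-2}\Div(W^2\nabla\,\cdot\,).
\end{equation}
Complexifying means that $\chi_1$ and $\chi_2$ take complex values, and quadratic forms are then extended as Hermitian forms. The phase mode $iQ_\sigma$ is $(\chi_1,\chi_2)=(0,1)$. Fix a radial $\varphi\in C_c^\infty(B_1)$ with integral $1$. We call $\chi$ \emph{normalized} if $\int\varphi\chi_2=0$. Define
\begin{align*}
\|\chi\|^2&=\int W^2\big(|\nabla\chi|^2+\jr^{-2}|\chi|^2\big),\qquad\cE(\chi)=\int W^2\big(|\nabla\chi|^2-\chi_1\cK\chi_1\big),\\
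\cN(\chi)&=\int\jr^{-2\alpha}\big(|\nabla\chi|^2+\jr^{-2}|\chi|^2\big)+\int_{r<1/b}\jr^{1-2\alpha}|\partial_r\chi|^2 .
\end{align*}
For fixed $\sigma$, both $\|\chi\|^2$ and $\cN(\chi)$ are equivalent to $\|\xi\|_{\dot H^1}^2$. Uniformly in $\sigma$ we only have $\|\chi\|^2\lesssim\cN(\chi)$. The weights in $\cN$ are polynomial, whereas $W$ decays exponentially up to $r\sim1/b$.

\begin{proposition}\label{P:Lyap}
There are bounded quadratic forms $\cF$ and $\cD$, unchanged by adding a constant to $\chi_2$, such that on the domain of $\cA$
\begin{equation}\label{Lyap}
\Re\cF(\cA\chi,\chi)=-\eta\,\cD(\chi).
\end{equation}
There are constants $c,C,R>0$ such that, for normalized $\chi$, we have $|\cF(\chi)|\le C\|\chi\|^2$, $|\cF(\chi)-\cE(\chi)|\le C\eta\|\chi\|^2$, and
\begin{equation}\label{Gard}
\cF(\chi)\ge c\|\chi\|^2-C\|\chi\|_{L^2(B_R)}^2,\qquad\cD(\chi)\ge c\,\cN(\chi)-C\|\chi\|_{L^2(B_R)}^2 .
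\end{equation}
\end{proposition}

\begin{proof}
It is enough to consider real $\chi_1,\chi_2$.

\textbf{Step 1:} \emph{Lower order terms.} By \eqref{Wb}, Lemma \ref{L:shape} and the Stein--Weiss inequality with $a_1=a_2=\beta$,
\begin{gather}
\Big|\int\big(K*(W^pf)\big)W^pg\Big|\lesssim\|\epsilon\jr^{-1}Wf\|_2\,\|\epsilon\jr^{-1}Wg\|_2,\label{K1}\\
\|\jr^{1-\alpha}\cK f\|_2\lesssim\big\|(\epsilon+o(1))\jr^{-\alpha-1}f\big\|_2 .\label{K2}
\end{gather}
If $m(r)>0$ is nonincreasing on $[R_0,\infty)$ and $f(R_0)=0$, then
\[
\int_{R_0}^\infty mr^{-2}|f|^2\,dr\le4\int_{R_0}^\infty m|f'|^2\,dr .
\]
This follows by integration by parts from $\int_r^\infty ms^{-2}ds\le m(r)/r$. After enlarging $R_0$, it applies to $m=r^3W^2$ by Lemma \ref{L:shape}, and to $m=r^3\jr^{-2\alpha}$. So $\|\chi\|^2$ and $\cN(\chi)$ are controlled by their gradient parts and $\|\chi\|^2_{L^2(B_{2R_0})}$. The local part of $\cK$ contributes $o(1)\|\chi\|^2$ to $\cE$. With \eqref{K1}, this shows that $\cE$ satisfies the upper and lower bounds claimed for $\cF$, if $R$ is large.

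\textbf{Step 2:} \emph{The energy identity.} Let $\chi\in C_c^\infty$. The operators $\Delta_W$ and $\cK$ are symmetric in $L^2(W^2dy)$. Hence the first two terms of \eqref{Achi} contribute nothing to $\cE(\cA\chi,\chi)$. The transport term contributes
\[
\int\Div(W^2\nabla\theta)|\nabla\chi|^2-2\int W^2\Big(\theta''|\partial_r\chi|^2+\frac{\theta'}r|\nabla_\omega\chi|^2\Big)+2\int W^2\theta'\,\partial_r\chi_1\,\cK\chi_1 .
\]
By \eqref{theta}, this means that $\cE(\cA\chi,\chi)=-\eta\cD_0(\chi)$, where
\[
\cD_0(\chi)=\int(W^2+4rq\rho)|\partial_r\chi|^2+(2\rho-W^2)|\nabla_\omega\chi|^2-2r\rho\,\partial_r\chi_1\,\cK\chi_1 .
\]
Enlarge $R_0$ so that $W^2\le\rho$ for $r\ge R_0$. By Lemma \ref{L:shape}, both gradient coefficients are at least $\rho$ there, and the radial one is at least $2r\rho$ on $[R_0,1/b]$. On $B_{R_0}$ they are at least $-C_0W^2$ for some constant $C_0\geq1$. The last term is $O(\cN^{1/2}\|\jr^{1-\alpha}\cK\chi_1\|_2)$.

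\textbf{Step 3:} \emph{A localized virial correction.} Let $\mathbf a=\vartheta(r/L)y$, where $\vartheta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\mathcal X(\chi)=\Im\int\bar\psi\,\mathbf a\cdot\nabla\psi,\qquad\psi=W\Big(\chi-i\int\varphi\chi_2\Big).
\]
If $\chi_s=\cA\chi$, then $\psi_s=i\Delta\psi+H$. Here $H$ collects the term with $\Delta W/W$, the last two terms of \eqref{Achi}, and the derivative of $\int\varphi\chi_2$. We integrate by parts in the latter. For normalized $\chi$ this gives $\|H\|_{L^2(B_{2L})}\le C_LE$, where
\[
E=\|\chi\|_{L^2(B_{2L})}+\|\jr^{1-\alpha}\cK\chi_1\|_2+\eta\,\cN^{1/2}.
\]
By the virial identity, the derivative of $\mathcal X$ along the flow is the bounded form
\begin{align*}
\dot{\mathcal X}&=\int2\,\partial_ja_k\Re(\partial_j\bar\psi\,\partial_k\psi)-\tfrac12(\Delta\Div\mathbf a)|\psi|^2+\Im\big(\bar H(2\mathbf a\cdot\nabla\psi+\psi\Div\mathbf a)\big)\\
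&\ge2\int_{r<L}W^2|\nabla\chi|^2-C\int_{L<r<2L}W^2|\nabla\chi|^2-C_L\,\cN^{1/2}E ,
\end{align*}
with $C$ independent of $L$. Fix $L\ge R_0$ so large that $CC_0W^2\le\rho/2$ for $r\ge L$. Set
\[
\cF=\cE-2C_0\eta\,\mathcal X,\qquad\cD=\cD_0+C_0\dot{\mathcal X}.
\]
Then \eqref{Lyap} holds on the core $C_c^\infty$, and hence on the domain. By Steps 1 and 2, $\cD\ge c\,\cN-C\cN^{1/2}E$. For $R\ge2L$, \eqref{K2} gives
\[
E\le C\|\chi\|_{L^2(B_R)}+C\big(e^{-R/2}+o(1)\big)\cN^{1/2}.
\]
Taking $R$ large proves the bound for $\cD$. The bounds for $\cF$ follow from Step 1 and $|\mathcal X|\lesssim\|\chi\|^2$.
\end{proof}

We now pass to the limit $\sigma\to0$. This is where the Liouville theorem enters.

\begin{lemma}\label{L:comp}
Let $\sigma_n\to0$. Let $\chi^n$ be complexified and normalized, with $\|\chi^n\|=1$. In each of the two cases below, a subsequence converges in $L^2_{\rm loc}$ to some $\chi\ne0$, and $f=Q\chi$ belongs to $H^1$.
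\begin{enumerate}
\item[a.] If $\limsup\cF(\chi^n)\le0$, then $(L_+f_1,f_1)+(L_-f_2,f_2)\le0$.
\item[b.] If $\cD(\chi^n)\le0$ and $(\cA-\mu_n)\chi^n\in\cS$ for some $\mu_n\in\C$, then $f_2=0$ and $f_1\in\Span\{\partial_jQ\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence is bounded in $H^1_{\rm loc}$, and $\|\chi^n\|_{L^2(B_R)}\gtrsim1$ by \eqref{Gard}. So a subsequence has a nonzero limit with $\int Q^2|\nabla\chi|^2<\infty$. Since $\int_r^\infty Q^2s^3ds\lesssim r^3Q^2$ for large $r$, integration by parts as in Step 1 above gives $f\in H^1$. Moreover, $\int Q^2|\nabla\chi_j|^2=(L_-f_j,f_j)$.

a. By \eqref{K1} and Lemma \ref{L:shape}, the potential term of $\cE$ converges to $2\int(|y|^{-2}*(Qf_1))Q\bar f_1$. The claim follows by lower semicontinuity.

b. Now \eqref{Gard} shows that $\cN(\chi^n)$ is bounded. Therefore
\begin{equation}\label{growth}
\int\jr^{-3}|\partial_r\chi|^2+\jr^{-4}|\nabla\chi|^2+\jr^{-6}|\chi|^2<\infty .
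\end{equation}
In particular, $e^{cr}f\in H^1$ for all $c<1$. By \eqref{Achi} and \eqref{K2}, $\cA\chi^n\to Q^{-1}\mathcal Lf$ in distributions. The basis $iQ_\sigma$, $(\alpha+y\cdot\nabla)Q_\sigma$, $\partial_jQ_\sigma$ of $\cS$ converges locally uniformly to a basis of
\[
\cS_0=\Span\{(0,Q),\,(\Lambda Q,0),\,(\partial_jQ,0)\}.
\]
Let $c_n\in\C^6$ be the coordinates of $(\cA-\mu_n)\chi^n$ in this basis.

If $|\mu_n|+|c_n|\to\infty$ along a subsequence, we divide by this quantity and find $f\in\cS_0$. Otherwise, $(\mathcal L-\mu)f\in\cS_0$ for some $\mu$. If $\mu\ne0$, then $\mathcal L-\mu$ is invertible on $\cS_0$, so Proposition \ref{P:Liou} again gives $f\in\cS_0$. If $\mu=0$, we use \eqref{ker} and \eqref{alg}. In every case,
\[
f_1\in\Span\{\Lambda Q,\partial_jQ\},\qquad\chi_2\in\Span\{1,y_j,r^2\}.
\]
By the first term in \eqref{growth}, each spherical component of $\chi$ is $O(r^{1/2})$. This excludes $y_j$, $r^2$ and $\Lambda Q/Q=-(1+o(1))r$. The normalization excludes the constant.
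\end{proof}

\subsection{Proof of Proposition \ref{P:lin}}
Suppose that \eqref{goal} fails along a sequence $\sigma\to0$, for some $\mu$ and $\chi\notin\cS$. The projection on a single spherical harmonic commutes with $\cA$ and preserves $\cS$. So we may assume that $\chi$ involves only one harmonic, of degree $\ell$. Passing to a subsequence, we have $\ell=0$ throughout, or $\ell\ge2$ throughout, or the harmonic is a fixed $y_j/r$.

\textbf{Step 1:} \emph{The case $\ell\ne1$.} If $\ell\ge2$, let $\mathcal Y=\C\chi$. If $\ell=0$, let $\mathcal Y$ be the span of $\chi$ and $Z/Q_\sigma$ modulo the phase mode, so that $\dim\mathcal Y=2$. We represent its elements by normalized functions. The operator $\cA$ acts on $\mathcal Y$, and its eigenvalues there have nonnegative real part.

Every element of $\mathcal Y$ is sent into $\cS$ by $\cA-\mu$, and none has a component of degree one. By Lemma \ref{L:comp}b, $\cD$ is positive definite on $\mathcal Y$ for small $\sigma$. Applying \eqref{Lyap} to eigenvectors, we see that no eigenvalue on $\mathcal Y$ is purely imaginary. Thus $e^{s\cA}\to0$ on $\mathcal Y$ as $s\to-\infty$, and
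\[
\cF(\tilde\chi)=-2\eta\int_{-\infty}^0\cD(e^{s\cA}\tilde\chi)\,ds<0\qquad\text{for }\tilde\chi\in\mathcal Y\setminus\{0\}.
\]
For $\ell\ge2$ this contradicts Lemma \ref{L:comp}a, because $L_\pm$ are positive on those harmonics. For $\ell=0$, choose $\tilde\chi\in\mathcal Y$ with $\|\tilde\chi\|=1$ and $\int W\tilde\chi_1V_0Q=0$. Its limit in Lemma \ref{L:comp}a has $f_1\perp V_0Q$. By \eqref{radpos} and \eqref{ker}, $f_1=0$ and $f_2\in\C Q$. The normalization gives $f=0$, a contradiction.

\textbf{Step 2:} \emph{Momentum and center of mass.} Let the harmonic be $y_j/r$. The translation and Galilean modes $\mathsf t=\partial_jQ_\sigma/Q_\sigma$ and $\mathsf g=iy_j$ satisfy, pointwise,
\[
\cA\mathsf t=b\,\mathsf t,\qquad\cA\mathsf g=-b\,\mathsf g-2\,\mathsf t .
\]
Define the antisymmetric bilinear form
\[
\Omega(\chi,\tilde\chi)=\int\vartheta(2br)\,W^2(\chi_1\tilde\chi_2-\chi_2\tilde\chi_1).
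\]
For $\tilde\chi\in\{\mathsf t,\mathsf g\}$ we claim that
\begin{equation}\label{sympl}
|\Omega(\cA\chi,\tilde\chi)+\Omega(\chi,\cA\tilde\chi)|\lesssim e^{-1/(8b)}\|\chi\| .
\end{equation}
Indeed, by \eqref{Achi} and \eqref{theta}, integration by parts leaves three kinds of terms. The first is $2\eta\,\Omega(\chi,\tilde\chi)=O(\eta\|\chi\|)$. The second kind carries a derivative of the cutoff. It is supported in $\frac1{2b}\le r\le\frac1b$, where $W\lesssim e^{-1/(4b)}$, $|\theta'|\lesssim1$ and $|\tilde\chi|+|\nabla\tilde\chi|\lesssim1/b$. The third is
\[
\int\big(\vartheta(2br)-1\big)W^2(\chi_1\cK\tilde\chi_1-\tilde\chi_1\cK\chi_1),
\]
where we used the symmetry of $\cK$. The local parts cancel, and $\tilde\chi_1$ is bounded, so \eqref{K1} applies. This proves \eqref{sympl}.

We have $(\cA-\mu)\chi=c\,\mathsf t$ for some $c\in\C$. Taking $\tilde\chi=\mathsf t$ in \eqref{sympl} and using $|\mu+b|\ge b$, we get $\Omega(\chi,\mathsf t)=o(b)\|\chi\|$. Taking $\tilde\chi=\mathsf g$ then gives
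\begin{equation}\label{com}
(\mu-b)\,\Omega(\chi,\mathsf g)+c\,\Omega(\mathsf t,\mathsf g)=o(b)\|\chi\|,\qquad\Omega(\mathsf t,\mathsf g)\to-M/2 .
\end{equation}
We are free to add a multiple of $\mathsf t$ to $\chi$, changing $c$ accordingly.

\textbf{Step 3:} \emph{The case $\ell=1$.} Suppose that $\cD(\chi)\le0$ or $\cF(\chi)\le o(1)\|\chi\|^2$. By Lemma \ref{L:comp} and \eqref{ker}, every subsequence of $Q\chi/\|\chi\|$ then has a limit point that is a nonzero multiple of $(\partial_jQ,0)$. Hence
\begin{equation}\label{pair}
|\Omega(\chi,\mathsf g)|\gtrsim\|\chi\| .
\end{equation}

If $\mu\ne b$, choose $\chi$ with $c=0$. Then \eqref{Lyap} reads $\Re\mu\,\cF(\chi)=-\eta\cD(\chi)$, so $\cF(\chi)\le0$ or $\cD(\chi)\le0$. Now \eqref{com} and \eqref{pair} give $\mu=b+o(b)$, which is also true if $\mu=b$. The same alternative holds for the eigenvector $\mathsf t$. So \eqref{Gard} gives $\|\mathsf t\|\lesssim\|\mathsf t\|_{L^2(B_R)}\lesssim1$.

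Finally, choose $\chi$ instead with $\Omega(\chi,\mathsf g)=0$. Then $c=o(b)\|\chi\|$ by \eqref{com}. By \eqref{Lyap} and \eqref{Gard},
\[
\Re\mu\,\cF(\chi)=-\Re\cF(c\,\mathsf t,\chi)-\eta\,\cD(\chi)\le o(b)\|\chi\|^2 .
\]
Since $\Re\mu\ge b/2$, we get $\cF(\chi)\le o(1)\|\chi\|^2$. So \eqref{pair} holds, which contradicts the choice of $\chi$. This proves \eqref{goal} and Proposition \ref{P:lin}. \qed

\section{Modulation and convergence to $Q_\sigma$}\label{S:mod}

In this section $\sigma$ is fixed and $\|\cdot\|$ is the $\dot H^1$ norm. Choose $S>0$ with $\|e^{S\cA}(1-\Pi)\|\le1/4$. Constants may depend on $\sigma$ and $S$.

\subsection{Two lemmas}

\begin{lemma}\label{L:step}
Let $w(0)=Q_\sigma+\xi_0\in H^1$, with $\|\xi_0\|$ small. Then the solution of \eqref{weq} exists on $[0,S]$, and
\[
\sup_{0\le s\le S}\|w(s)-Q_\sigma-e^{s\cA}\xi_0\|=o(\|\xi_0\|).
\]
\end{lemma}

\begin{proof}
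Let $G(z)$ be $|z|^p$ or $|z|^{p-2}z$, and let $a\in\{p,p-1\}$ be its degree. Put
\[
\mathcal R=G(Q_\sigma+\xi)-G(Q_\sigma)-G'(Q_\sigma)\xi .
\]
If $a=1$, then $\mathcal R=0$. Otherwise let $\tau=\min\{a-1,1\}$. Treat the regions $|\xi|\le W/2$ and $|\xi|>W/2$ separately, and use $|\nabla Q_\sigma|\lesssim W/\jr$. This gives
\[
|\mathcal R|\lesssim(W+|\xi|)^{a-1-\tau}|\xi|^{1+\tau},\qquad|\nabla\mathcal R|\lesssim(W+|\xi|)^{a-1-\tau}|\xi|^\tau\big(|\nabla\xi|+\jr^{-1}|\xi|\big).
\]
Let $Y_a$ be the space with norm $\|f\|_{4/a}+\|\nabla f\|_{4/(a+1)}$. By the Sobolev and Hardy inequalities, $G:\dot H^1\to Y_a$ is differentiable at $Q_\sigma$. Since $p+\gamma>4$, the Hardy--Littlewood--Sobolev inequality shows that the bilinear map $(f,g)\mapsto\nabla((K*f)g)$ is bounded from $Y_p\times Y_{p-1}$ to $L^m$, where
\[
\frac1m=\frac{2p+\gamma-4}4\in\Big(\frac12,\frac34\Big).
\]
Hence $\xi=w-Q_\sigma$ solves $\xi_s=\cA\xi+N(\xi)$, with $\|\nabla N(\xi)\|_m=o(\|\xi\|)$.

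The difference $d=\xi-e^{s\cA}\xi_0$ solves $d_s=\cA_0d+\mathcal Bd+N(\xi)$ with $d(0)=0$. The exponent $m$ is dual to a Strichartz exponent in 4d. By \eqref{free} and the Strichartz estimate for $\nabla d$,
\[
\|d(s)\|\lesssim\int_0^s\|d(s')\|\,ds'+o\Big(\sup_{[0,s]}\|\xi\|\Big),\qquad s\le S .
\]
Gronwall's inequality and a continuity argument give the stated bound as long as the solution exists. Together with conservation of mass, it bounds the $H^1$ norm. So the solution exists on all of $[0,S]$.
\end{proof}

For $\mathbf p=(\theta,l,y_0)\in\R\times\R\times\R^4$, let $\mathcal G_{\mathbf p}w=e^{i\theta+\alpha l}w(e^ly+y_0)$. This map multiplies the norm by $e^{(1-\sigma)l}$.

\begin{lemma}\label{L:mod}
For small $\xi\in\dot H^1$ there is $\mathbf p$ such that $\tilde\xi=\mathcal G_{\mathbf p}(Q_\sigma+\xi)-Q_\sigma$ satisfies
\[
\Pi\tilde\xi=0,\qquad|\mathbf p|\lesssim\|\Pi\xi\|+o(\|\xi\|),\qquad\|\tilde\xi\|\le\|\xi\|+C|\mathbf p| .
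\]
\end{lemma}

\begin{proof}
By Theorem \ref{T1}a, $\mathcal G_{\mathbf p}Q_\sigma-Q_\sigma=\mathbf E\mathbf p+o(|\mathbf p|)$ in $\dot H^1$, where $\mathbf E:\R^6\to\cS$ is an isomorphism. The adjoints of $\mathcal G_{\mathbf p}$ are strongly continuous and $\Pi$ has finite rank. So $\Pi\mathc G_{\mathbf p}\to\Pi$ in operator norm as $\mathbf p\to0$. On the ball $|\mathbf p|\le C\|\xi\|$, the equation $\Pi\tilde\xi=0$ therefore reads
\[
\mathbf p=-\mathbf E^{-1}\Pi\xi+o(\|\xi\|).
\]
Brouwer's theorem gives a solution, and the estimates follow.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We construct times $0=t_0<t_1<\cdots$ and parameters $\lambda_n,x_n,\theta_n$ such that
\[
u(x,t_n)=\frac{e^{i\theta_n}}{\lambda_n^{\alpha+i/b}}(Q_\sigma+\xi_n)\Big(\frac{x-x_n}{\lambda_n}\Big),\qquad\Pi\xi_n=0,\qquad\|\xi_n\|\le C2^{-n}\delta_0 .
\]
For $n=0$ this follows from Lemma \ref{L:mod}, with $|\lambda_0-1|+|x_0|+|\theta_0|\lesssim\delta_0$.

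Given the data at step $n$, put
\[
T_n=t_n+\frac{\lambda_n^2}{2b},\qquad\tilde\lambda_n(t)=\sqrt{2b(T_n-t)}=\lambda_ne^{-bs},
\]
and write $u=e^{i\theta_n}\tilde\lambda_n^{-\alpha-i/b}w((x-x_n)/\tilde\lambda_n,s)$. Then $w$ solves \eqref{weq} with $w(0)=Q_\sigma+\xi_n$. By Lemma \ref{L:step}, $u$ exists up to the time $t_{n+1}$ at which $s=S$, and
\begin{equation}\label{between}
\|w(s)-Q_\sigma\|\lesssim2^{-n}\delta_0\quad\text{for }0\le s\le S .
\end{equation}
Moreover, $\xi=w(S)-Q_\sigma$ satisfies $\|\xi\|\le(\frac14+o(1))\|\xi_n\|$ and $\Pi\xi=o(\|\xi_n\|)$. If $\delta$ is small, Lemma \ref{L:mod} produces the data at step $n+1$, with $\|\xi_{n+1}\|\le\frac12\|\xi_n\|$ and
\[
\Big|\frac{\lambda_{n+1}}{e^{-bS}\lambda_n}-1\Big|+\frac{|T_{n+1}-T_n|}{\lambda_n^2}+\frac{|x_{n+1}-x_n|}{\lambda_n}+|\theta_{n+1}-\theta_n|\lesssim2^{-n}\delta_0 .
\]

It follows that $\lambda_n\sim e^{-bSn}$, and that $(T_n,x_n,\theta_n)$ converges to a limit $(T,x_*,\theta_*)$ with
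\begin{equation}\label{limit}
\lambda_n^{-2}|T-T_n|+\lambda_n^{-1}|x_*-x_n|+|\theta_*-\theta_n|\lesssim2^{-n}\delta_0 .
\end{equation}
In particular $t_n\to T$, and the case $n=0$ gives the stated bound on the parameters.

On $[t_n,t_{n+1}]$, replacing $(T_n,x_n,\theta_n)$ by $(T,x_*,\theta_*)$ changes $w$ into $\mathcal G_{\mathbf p}w$. By \eqref{limit}, $|\mathbf p|\lesssim2^{-n}\delta_0$. With \eqref{between}, we obtain
\[
\|\varepsilon(t)\|\lesssim2^{-n}\delta_0\sim\delta_0\,\lambda(t)^\nu,\qquad\nu=\frac{\log2}{bS}.
\]
Finally, $\|\nabla u(t)\|_2=\lambda(t)^{\sigma-1}\|Q_\sigma+\varepsilon(t)\|$. So $T$ is the blow-up time and the rate is as claimed. \qed

\end{document}
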